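\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\mc}{\mathcal}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\mathsf a}
\newcommand{\lb}{\mathsf b}
\newcommand{\lc}{\mathsf c}
\newcommand{\lo}{\mathsf e}

\title{Failure of KPZ universality for an ergodic\\ kinetically constrained exclusion process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper we exhibit a translation invariant exclusion process on the strip $\Z\times\{0,1,2\}$, with nearest-neighbour jumps and constraints, which violates both the strong and the weak KPZ universality predictions. The process is ergodic for Bernoulli measures, has a single conservation law and a parabolic flux, and satisfies the classical Boltzmann-Gibbs principle. We prove that 1) at fixed asymmetry and high density, its dynamical exponent is an explicit function $z(\rho)$ which takes every value in $(1,3/2]$; 2) under weak asymmetry, its equilibrium fluctuations converge to the stochastic Burgers equation if $z(\rho)>4/3$, and do not if $z(\rho)<4/3$. Hence ergodicity does not imply the second-order Boltzmann-Gibbs principle, and weak KPZ universality does not imply strong KPZ universality.
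\end{abstract}

\section{Introduction}

The Boltzmann-Gibbs principle of Brox and Rost \cite{BR} replaces, inside space-time averages, a local function of a conservative particle system by a multiple of the density. Its second-order version, due to Gon\c calves and Jara \cite{GJ}, adds a multiple of the square of the density. The same expansion, used formally, is what places driven lattice gases in the KPZ class \cite{BKS,Sp}. The formal argument asks only for a local, translation invariant dynamics in dimension one, a single conserved quantity, a stationary measure with short range correlations, and a flux with non-zero curvature. It makes two predictions. The \emph{strong} one is that density fluctuations of wavelength $n$, seen from the characteristic, evolve on the time scale $n^{3/2}$. The \emph{weak} one is that, with an asymmetry of order $n^{-1/2}$, they converge on the time scale $n^2$ to the stochastic Burgers equation.

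For the simple exclusion process both predictions are theorems \cite{BG,FS,BS}. For general non-degenerate lattice gases, superdiffusive bounds were obtained in \cite{QV}. The weak prediction was proved for large classes of gradient systems in \cite{GJ,GJSe,GP}, by means of a spectral gap inequality. Gon\c calves, Jara and Simon \cite{GJS} dispensed with that inequality for polynomial currents, when the exchange rates are bounded below. They also showed that, at fixed asymmetry, the field does not evolve before the time $n^{4/3}$, and they proposed kinetically constrained exclusion processes as a next target. The weak prediction has since been confirmed for constrained models which possess mobile clusters \cite{BGS,GRS}. The classical principle, however, is a qualitative consequence of ergodicity. One may therefore ask whether KPZ behaviour needs any quantitative assumption on the dynamics at all.

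Here we show that it does. We construct a kinetically constrained exclusion process which meets every requirement of the formal argument, and whose fluctuations at density $\rho\in(1/2,1)$ are governed by the decreasing function
\begin{equation}\label{eq:z}
z(\rho)=1+\frac{2\log(1/\rho)}{\log\big(\rho/(1-\rho)\big)}.
\end{equation}
We have $z=3/2$ at the root $\rho_1\approx0.755$ of $\rho^5=1-\rho$, and $z=4/3$ at the root $\rho_2\approx0.797$ of $\rho^7=1-\rho$. For $\rho\ge\rho_1$ the dynamical exponent is $z(\rho)$, so the strong prediction fails for $\rho>\rho_1$. The weak prediction holds for $\rho<\rho_2$ and fails for $\rho>\rho_2$. Between $\rho_1$ and $\rho_2$ the weak prediction is true and the strong one is false, with exponents arbitrarily close to $4/3$. In particular, convergence to the stochastic Burgers equation cannot by itself improve the exponent $4/3$ of \cite{GJS}. Neither transition is visible in the flux or in the stationary measure.

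The mechanism is the following. A block of $\ell$ full columns has probability $\rho^{2\ell}$, and it can only be removed by unzipping it completely, which takes a time $(\rho/(1-\rho))^\ell$. Such blocks store mass without obstructing the current. A density wave travels past them, and it is damped by those whose lifetime is comparable to its period.

The effect of heavy-tailed trapping on a drifting particle is classical \cite{KKS}. Exclusion processes are known or predicted to leave the KPZ class in the presence of quenched disorder \cite{JSI}, heavy-tailed waiting times \cite{CB}, long jumps \cite{GJ18}, or several conservation laws \cite{PSSS}. We do not know of an earlier example with none of these features. Our constraint combines that of the East model \cite{JE} with a zipper in the sense of Kittel \cite{Ki}; exponentially slow relaxation caused by local rules also appears in \cite{BGKL}. Unlike the most commonly studied constraints, ours is not monotone in the configuration (see \cite{Sh} for the ergodicity of one-dimensional constrained lattice gases). Our results say nothing against universality for rates which are bounded below.

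The paper is organized as follows. Section~\ref{sec:frame} contains the model and the results. In Section~\ref{sec:appl} we deduce the behaviour of the fluctuation field from the Boltzmann-Gibbs principles and from a decorrelation estimate. In Section~\ref{sec:first} we develop a substitute for the spectral gap and prove the first-order principle. The decorrelation estimate is proved in Section~\ref{sec:dec}, and the second-order principle in Section~\ref{sec:second}.

\section{Framework and statement of the results}\label{sec:frame}

\subsection{The microscopic dynamics}

A configuration is $\omega=(\eta_x,\zeta^1_x,\zeta^2_x)_{x\in\Z}\in(\{0,1\}^3)^\Z$. We call the lane $\eta$ the \emph{road}, and the other two lanes the \emph{substrate}. The state $\sigma_x=(\zeta^1_x,\zeta^2_x)$ of the substrate in column $x$ is written as a letter:
\[
\la=(1,1),\qquad \lb=(0,1),\qquad \lc=(1,0),\qquad \lo=(0,0).
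\]
Column $x$ is \emph{open} if $\zeta^2_x=0$, that is, if $\sigma_x\in\{\lc,\lo\}$. A \emph{run} is a block of consecutive letters $\la$. There are three types of moves:
\begin{enumerate}
\item[(0)] $\eta_x$ and $\eta_{x+1}$ are exchanged. This is always allowed.
\item[(1)] $\eta_x$ and $\zeta^1_x$ are exchanged. This is allowed if $x$ is open, or if both $\sigma_{x-1}\ne\la$ and $\sigma_{x+1}\ne\lb$.
\item[(2)] $\zeta^1_x$ and $\zeta^2_x$ are exchanged. This is allowed if $x+1$ is open.
\end{enumerate}
Moves of type 1 perform $\la\leftrightarrow\lb$ and $\lc\leftrightarrow\lo$, and moves of type 2 perform $\lb\leftrightarrow\lc$. Let $c^i_x$ be the indicator that the move of type $i$ at $x$ is allowed, and let $\nabla^i_xf$ be the increment of $f$ under this move. The generator is $\mc L=\mc S+\eps\mc A$, where
\[
\mc Sf=\sum_{x\in\Z}\sum_{i=0}^2c^i_x\nabla^i_xf,\qquad
\mc Af=\sum_{x\in\Z}(\eta_x-\eta_{x+1})\nabla^0_xf .
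\]
Thus particles on the road jump to the right at rate $1+\eps$ and to the left at rate $1-\eps$. Given the scaling parameter $n$, we take $\eps=\eps_0n^{-\gamma}$ with $0<|\eps_0|\le1$ and $\gamma\ge0$.

No constraint depends on the two sites being exchanged. Hence $\mc S$ is symmetric for every Bernoulli product measure $\nu_\rho$, while $\mc A$ is antisymmetric, as it is for the simple exclusion process. So $\nu_\rho$ is invariant. We fix $\rho\in(1/2,1)$ and write $z=z(\rho)$ and $\chi=\rho(1-\rho)$. The symbols $P$, $E$, $\langle\cdot,\cdot\rangle$, $\|\cdot\|$ and $\|\cdot\|_1$ denote probability, expectation, scalar product, $L^2$ norm and $L^1$ norm under $\nu_\rho$, and $\E$ refers to the stationary process. A bar denotes centering and $\tau_x$ denotes translation. The Dirichlet form is
\[
D(f)=\frac12\sum_{x,i}E\big[c^i_x(\nabla^i_xf)^2\big].
\]

The conserved density is $\xi_x=\eta_x+\zeta^1_x+\zeta^2_x$. We have $\mc L\xi_x=j_{x-1}-j_x$, where
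\begin{equation}\label{eq:current}
\begin{split}
j_x&=\eta_x-\eta_{x+1}+\eps(\eta_x-\eta_{x+1})^2,\\
(\eta_x-\eta_{x+1})^2&=2\chi+(1-2\rho)(\bar\eta_x+\bar\eta_{x+1})-2\bar\eta_x\bar\eta_{x+1}.
\end{split}
\end{equation}
The system is therefore of gradient type, its flux is $2\eps\rho(1-\rho)$, and its characteristic velocity is $v=\frac23\eps(1-2\rho)\neq0$. For $H$ in the Schwartz space $S(\R)$ put
\[
h_s(x)=\frac1{\sqrt n}H\Big(\frac{x-vs}n\Big),\qquad q_s(x)=h_s(x+1)-h_s(x).
\]
The \emph{density fluctuation field} on the time scale $n^\alpha$, $\alpha>0$, is
\[
\mc Y^n_t(H)=\sum_{x\in\Z}h_{tn^\alpha}(x)\,\bar\xi_x(tn^\alpha).
\]
Let $V=3\eta_0-\xi_0$. Dynkin's formula and \eqref{eq:current} give
\begin{equation}\label{eq:dynkin}
\mc Y^n_t(H)-\mc Y^n_0(H)=\mc M^n_t(H)+\mc I^n_t(H)+\mc R^n_t(H)+\mc B^n_t(H),
\end{equation}
where $\mc M^n(H)$ is a martingale and
\begin{align*}
\mc I^n_t(H)&=\int_0^{tn^\alpha}\sum_x\big(q_s(x)-q_s(x-1)+r_s(x)\big)\bar\eta_x(s)\,ds,\\
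\mc R^n_t(H)&=-\int_0^{tn^\alpha}\sum_x\partial_sh_s(x)\,\tau_xV(\omega_s)\,ds,\\
\mc B^n_t(H)&=-2\eps\int_0^{tn^\alpha}\sum_xq_s(x)\,\bar\eta_x(s)\bar\eta_{x+1}(s)\,ds .
\end{align*}
Here $r_s(x)=3\partial_sh_s(x)+\frac{3v}2(h_s(x+1)-h_s(x-1))$ has $\ell^2$ norm $O(n^{-3})$.

\subsection{The Boltzmann-Gibbs principles}

Throughout, $t_0>0$ is arbitrary. For a local function $W$, let $\psi_W(r)$ be its mean under $\nu_r$. Our first result says that the model has no hidden conservation law.

\begin{theorem}[First-order principle]\label{th:first}
The measure $\nu_\rho$ is ergodic. For every $\alpha>0$, every $H\in S(\R)$ and every local function $W$,
\[
\lim_{n\to\infty}\E\Big[\sup_{t\le t_0}\Big(\frac1{n^\alpha}\int_0^{tn^\alpha}\sum_xh_s(x)\,\tau_x\big\{W-\psi_W(\rho)-\tfrac13\psi_W'(\rho)\bar\xi_0\big\}(\omega_s)\,ds\Big)^2\Big]=0 .
\]
\end{theorem}

Since $\psi_V\equiv0$, the second-order expansion predicts that $\mc R^n$ can be discarded and that $\mc B^n$ is a quadratic functional of $\mc Y^n$. Put $\bar\xi^L_x=L^{-1}\sum_{i=1}^L\bar\xi_{x+i}$.

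\begin{theorem}[Second-order principle]\label{th:second}
Let $H\in S(\R)$ and $s,t\le t_0$.
\begin{enumerate}
\item[(i)] If $\alpha<(1+\gamma)\min\{z,3/2\}$, then $\E[\sup_{t\le t_0}\mc R^n_t(H)^2]\to0$.
\item[(ii)] If $\gamma=0$ and $\alpha<z\le3/2$, then $\E[\mc B^n_t(H)^2]\to0$.
\item[(iii)] If $\alpha=2$, then $\E[(\mc B^n_t(H)-\mc B^n_s(H))^2]\le Cn^{1-2\gamma}|t-s|^{3/2}$. If moreover $\gamma=1/2$, then for $\delta\in(0,1)$
\[
\limsup_{n\to\infty}\E\Big[\Big(\mc B^n_t(H)+\frac{2\eps}9\int_0^{tn^2}\sum_xq_s(x)\big(\bar\xi_x^{\lfloor\delta n\rfloor}(s)\big)^2ds\Big)^2\Big]\le C\delta .
\]
\end{enumerate}
\end{theorem}

\subsection{The behaviour of the fluctuation field}

\begin{definition}
The field \emph{decorrelates} if, for all $G,H\in S(\R)$ and $t_0>0$,
\[
\lim_{n\to\infty}\int_0^{t_0}\sup_{y\in\R}\big|\E\big[\mc Y^n_t(H(\cdot-y))\,\mc Y^n_0(G)\big]\big|^2dt=0 .
\]
\end{definition}

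The variables $\mc Y^n_t(H)$ have bounded fourth moments, so their covariances pass to the limit. Consequently, if the field decorrelates, then no subsequence converges, even in finite-dimensional distributions and in any other deterministic moving frame, to a process which is continuous in probability at $t=0$. This excludes the stochastic Burgers equation and the slope of the stationary KPZ fixed point, whatever their coefficients.

\subsubsection{Fixed asymmetry}

\begin{theorem}[The dynamical exponent]\label{th:strong}
Let $\gamma=0$ and $\rho\in[\rho_1,1)$, so that $z\in(1,3/2]$.
\begin{enumerate}
\item[(i)] If $\alpha<z$, then $\E[(\mc Y^n_t(H)-\mc Y^n_0(H))^2]\to0$ for all $t>0$ and $H\in S(\R)$.
\item[(ii)] If $\alpha>z$, the field decorrelates.
\end{enumerate}
In particular, for $\rho>\rho_1$ the field decorrelates on the KPZ time scale $n^{3/2}$.
\end{theorem}

\begin{remark}
The $t^{1/3}$ law for current fluctuations fails as well. Let $J_t(x)$ be the net current across the space-time segment from $(x+\frac12,0)$ to $(x+\frac12+\lfloor vt\rfloor,t)$. Then
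\[
\sum_xh_0(x)\big(\xi_{x+\lfloor vt\rfloor}(t)-\xi_x(0)\big)=\sum_xq_0(x)J_t(x),
\]
and the right hand side has second moment at most $Cn^{-1}\mathrm{Var}\,J_t(0)$. By (ii), the bound $\mathrm{Var}\,J_t(0)=O(t^b)$ is false for every $b<1/z$, and $1/z>2/3$ when $\rho>\rho_1$.
\end{remark}

\subsubsection{Weak asymmetry}

\begin{theorem}[Threshold for the stochastic Burgers limit]\label{th:weak}
Let $\alpha=2$ and $\gamma\ge1/2$.
\begin{enumerate}
\item[(i)] If $(1+\gamma)z>2$, then $\mc Y^n$ converges in distribution, in the Skorokhod space of $S'(\R)$-valued paths, to the stationary energy solution of
\begin{equation}\label{eq:sbe}
\partial_t\mc Y=\tfrac13\Delta\mc Y+\beta\,\nabla\mc Y^2+\sqrt{2\chi}\,\nabla\mc W,
\end{equation}
where $\mc W$ is a space-time white noise, $\beta=2\eps_0/9$ if $\gamma=1/2$, and $\beta=0$ if $\gamma>1/2$.
\item[(ii)] If $(1+\gamma)z<2$, the field decorrelates.
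\end{enumerate}
In particular, for $\gamma=1/2$ the stochastic Burgers limit holds when $\rho<\rho_2$ and fails when $\rho>\rho_2$.
\end{theorem}

We do not treat the case $(1+\gamma)z=2$. At fixed asymmetry, we do not identify a limit on the time scale $n^{z}$, nor the exponent for $\rho<\rho_1$.

\subsubsection{Energy solutions}

\begin{definition}\label{def:energy}
A process $\mc Y$ is a \emph{stationary energy solution} of \eqref{eq:sbe} if there is a process $\mc B$ such that $\mc Y$ and $\mc B$ have continuous $S'(\R)$-valued paths and, for every $H\in S(\R)$:
\begin{enumerate}
\item[(a)] each $\mc Y_t$ is a white noise of variance $3\chi$;
\item[(b)] $\mc B(H)$ starts at $0$ and has zero quadratic variation, and $\mc Y_t(H)-\mc Y_0(H)-\frac13\int_0^t\mc Y_s(H'')ds-\mc B_t(H)$ is a martingale in the filtration of $(\mc Y,\mc B)$, with quadratic variation $2\chi t\int H'^2$;
\item[(c)] for each $t_0$, the pair $(\mc Y_{t_0-t},\mc B_{t_0-t}-\mc B_{t_0})_{t\le t_0}$ also satisfies (b);
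\item[(d)] $\mc B_t(H)=-\beta\lim_{\delta\to0}\int_0^t\int_\R\mc Y_s(\delta^{-1}\one_{(x,x+\delta]})^2H'(x)\,dx\,ds$ in $L^2$.
\end{enumerate}
\end{definition}

Gubinelli and Perkowski \cite{GP} proved that these conditions determine the law of $\mc Y$.

\section{Application to the fluctuation field}\label{sec:appl}

The negative statements come from the following estimate.

\begin{proposition}[Decorrelation]\label{pr:dec}
If $\gamma\le1$, $z\le3/2$ and $\alpha>(1+\gamma)z$, the field decorrelates.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{th:strong}]
In \eqref{eq:dynkin}, the second moments of $\mc M^n_t(H)$ and $\mc I^n_t(H)$ are $O(n^{\alpha-2})$ and $O(n^{2\alpha-4})$. So (i) follows from Theorem \ref{th:second} (i) and (ii). Part (ii) is Proposition~\ref{pr:dec}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:weak}]
In case (ii) we have $\gamma<1$ and $z<4/3$, and Proposition \ref{pr:dec} applies.

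In case (i) we have $2<(1+\gamma)\min\{z,3/2\}$, so $\mc R^n(H)$ vanishes uniformly on bounded time intervals. By Theorem \ref{th:first} with $W=\eta_0$, so does $\mc I^n_t(H)-\frac13\int_0^t\mc Y^n_s(H'')ds$. The last integral and $\mc B^n(H)$ are tight in the uniform topology, by Kolmogorov's criterion and Theorem \ref{th:second} (iii). The martingale $\mc M^n(H)$ has jumps of size $O(n^{-3/2})$, and by stationarity its predictable quadratic variation converges in $L^2$ to $2\chi t\int H'^2$. It therefore converges to a Brownian motion. By Mitoma's criterion $(\mc Y^n,\mc B^n)$ is tight, and its limit points are continuous.

Let $(\mc Y,\mc B)$ be a limit point. Condition (a) of Definition \ref{def:energy} is the central limit theorem. The martingale property in (b) passes to the limit by uniform integrability, and $\mc B(H)$ has zero quadratic variation by the first bound of Theorem \ref{th:second} (iii). That bound also gives (d) if $\gamma>1/2$. If $\gamma=1/2$, (d) follows from the second bound, after approximating the indicator function by Schwartz functions in $L^2(\R)$. Time reversal changes $\eps$ into $-\eps$, and all our estimates are uniform over translates of $H$. This gives (c). Uniqueness in law concludes the proof.
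\end{proof}

\section{Proof of the first-order Boltzmann-Gibbs principle}\label{sec:first}

We fix some notation for the rest of the paper. Put
\[
\varphi=\frac\rho{1-\rho}>1,\qquad \theta=\min\{z-1,\tfrac12\}.
\]
Then $\rho^2\le\varphi^{-\theta}$, with equality if $z\le3/2$. The letter $\la$ has probability $\rho^2$, and each of $\lb,\lc$ has probability $\chi=\rho^2/\varphi$. Let
\[
m=\lceil\log^2n\rceil,\qquad M=m^4,\qquad N=2M+1,\qquad I_L=[-L,L]\cap\Z .
\]
We always take $n$ large. We write $X\lesssim Y$ if $X\le Cm^CY$, with $C$ independent of $n$ and of the sizes of the boxes and runs involved. Run lengths $r,\ell$ will be $O(\log n)$, and times $T$ will be bounded by a fixed power of $n$. A quantity is \emph{negligible} if it is smaller than every power of $1/n$.

Let $\Gamma_L(f)$ be the sum of $\frac12c^i_x(\nabla^i_xf)^2$ over the road bonds inside $I_L$ and the moves of types 1 and 2 with $|x|<L$, and let $D_L(f)=E[\Gamma_L(f)]$. We will use that the symmetric simple exclusion process on $L$ sites has spectral gap at least $cL^{-2}$, for any number of particles \cite[Appendix 3]{KL}.

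\subsection{Moving particles through the substrate}

Let $J\subset I_{5m}$ be an interval. We first consider a non-conservative dynamics on the words $\sigma\in\{\la,\lb,\lc,\lo\}^J$. The two columns adjacent to $J$ are regarded as open, and a move of type 1 simply flips $\zeta^1_x$, producing the word $\sigma^x$. The Dirichlet form is
\[
\mc D_J(g)=\frac12\sum_{x\in J}E\big[c^1_x(g(\sigma^x)-g(\sigma))^2+c^2_x(\nabla^2_xg)^2\big].
\]
Let $\Sigma_r$ be the set of words with no run longer than $r$.

\begin{lemma}\label{le:path}
For every $g$, $\ \inf_{b\in\R}E[\one_{\Sigma_r}(g-b)^2]\lesssim\varphi^r\,\mc D_J(g)$.
\end{lemma}

\begin{proof}
We use canonical paths \cite{DS}. Let $\sigma^{[x]}$ be the word $\sigma$ with its letter at $x$ replaced by $\lc$. We first show that
\begin{equation}\label{eq:onesite}
E\big[\one_{\Sigma_r}(g(\sigma^{[x]})-g(\sigma))^2\big]\lesssim\varphi^r\,\mc D_J(g).
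\end{equation}
If $x$ is open, at most one move is needed. Assume that it is not, and let $y$ be the first open column to its right.

Suppose first that all letters in $(x,y)$ are $\la$. Let $[w,y)$ be the maximal, possibly empty, run ending at $y-1$. The following moves are allowed and lead from $\sigma$ to $\sigma^{[x]}$:
\begin{enumerate}
\item turn the letters of $[w,y)$ into $\lb$, from left to right;
\item turn the letters of $[x,y)$ into $\lc$, from right to left;
\item turn the letters of $(x,y)$ into $\lb$, from left to right;
\item turn the letters of $[w,y)\setminus\{x\}$ into $\la$, from right to left.
\end{enumerate}
In general, let $x_1>\dots>x_k$ be the positions of the letters $\lb$ in $(x,y)$. Apply the procedure successively at $x_1,\dots,x_k,x$. The same word is reached from $\sigma^{[x]}$ by applying it at $x_1,\dots,x_k$. Joining the first path to the reversal of the second gives a path from $\sigma$ to $\sigma^{[x]}$ of length $O(m)$.

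A word $\tilde\sigma$ on this path differs from $\sigma$ only at some of the $x_i$, where it has $\lc$ instead of $\lb$, at $x$, and in the one run being processed. Since $\lb$ and $\lc$ have the same probability, $P(\sigma)\le\varphi^{r+1}P(\tilde\sigma)$ for $\sigma\in\Sigma_r$. Moreover $\sigma$ is determined by $\tilde\sigma$, $y$, $\sigma_x$ and the endpoints of that run. So $O(m^3)$ paths pass through a given word, and the Cauchy-Schwarz inequality gives \eqref{eq:onesite}.

Now let $\sigma,\sigma'$ be independent. Let $\sigma^{(x)}$ be equal to $\sigma'$ on the left of $x$, to $\lc$ at $x$, and to $\sigma$ on the right of $x$. Its law is bounded by $C$ times that of $\sigma$, and it lies in $\Sigma_r$ if $\sigma$ and $\sigma'$ do. We have
\[
\sigma^{(\min J)}=\sigma^{[\min J]},\qquad (\sigma^{(x)})^{[x+1]}=(\sigma^{(x+1)})^{[x]},\qquad \sigma^{(\max J)}=(\sigma')^{[\max J]}.
\]
Hence \eqref{eq:onesite} yields $E[\one_{\Sigma_r}(\sigma)\one_{\Sigma_r}(\sigma')(g(\sigma)-g(\sigma'))^2]\lesssim\varphi^r\mc D_J(g)$. This proves the lemma if $P(\Sigma_r)\ge1/2$. We can ensure this by increasing $r$ by $O(\log m)$, which costs a power of $m$.
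\end{proof}

Next we use the road as a reservoir. Let $|\sigma_J|$ be the number of particles in the substrate over $J$, and let $K=|\sigma_J|+\sum_{x\in I_M}\eta_x$. Fix all the coordinates which are not counted in $K$, in such a way that the two columns adjacent to $J$ are open. Let $E_k$ be the expectation conditioned on these coordinates and on $K=k$.

\begin{lemma}\label{le:reservoir}
Let $|k-\rho N|\le m^3$. The density of the law of $\sigma_J$ under $E_k$, with respect to its law under $E$, lies in $[C^{-1},C]$. For every $f$, the function $g=E_k[f\mid\sigma_J]$ satisfies
\[
E_k[(f-g)^2]+\mc D_J(g)\lesssim E_k[\Gamma_M(f)].
\]
\end{lemma}

\begin{proof}
The density is proportional to the probability that a binomial variable with parameters $N,\rho$ equals $k-|\sigma_J|$. In this range consecutive binomial probabilities have ratio $1+O(1/m)$, and $|\sigma_J|=O(m)$. This proves the first claim.

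Given $\sigma_J$, the road is uniformly distributed, so the spectral gap bounds $E_k[(f-g)^2]$. Given $\sigma_J$, the event $\{\eta_x\ne\zeta^1_x\}$ has probability bounded below, and on this event $g(\sigma^x)-g(\sigma)=\nabla^1_xg$. Therefore
\[
\mc D_J(g)\le C\sum_{x\in J}\sum_{i=1,2}E_k[c^i_x(\nabla^i_xg)^2]\le CE_k[\Gamma_M(f)]+Cm\,E_k[(f-g)^2].\qedhere
\]
\end{proof}

Let $\Lambda\subset I_{4m}$ be an interval and $\Lambda^+=\Lambda+I_m$. Let $\Pi$ be an involutive permutation of the coordinates which moves only road sites in $I_M$ and substrate sites in $\Lambda$. Call $\omega$ \emph{regular} if each of the two components of $\Lambda^+\setminus\Lambda$ contains an open column and $|\sum_{I_M}\eta_x-\rho N|\le m^3/2$. If $\omega$ and $\Pi\omega$ are both regular, let $R(\omega)$ be the length of the longest run inside $\Lambda^+$ in either of them. Otherwise let $R(\omega)=\infty$. Then $R\circ\Pi=R$, $P(R=\infty)$ is negligible, and $P(R\ge r)\lesssim\varphi^{-\theta r}$.

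\begin{proposition}[Moving particle estimate]\label{pr:move}
For every $f$, $\ E[\one_{\{R\le r\}}(f\circ\Pi-f)^2]\lesssim\varphi^rD_M(f)$.
\end{proposition}

\begin{proof}
Sum over the $O(m^2)$ possible positions of two open columns of $\Lambda^+$, one on each side of $\Lambda$, and let $J$ be the interval strictly between them. Condition as in Lemma \ref{le:reservoir}. Only values with $|k-\rho N|\le m^3$ contribute, and $\Pi$ preserves $E_k$. For every constant $b$,
\[
E_k[\one_{\{R\le r\}}(f\circ\Pi-f)^2]\le4E_k[\one_{\Sigma_r}(f-b)^2]\le8E_k[(f-g)^2]+CE[\one_{\Sigma_r}(g-b)^2].
\]
We conclude by Lemmas \ref{le:path} and \ref{le:reservoir}.
\end{proof}

\subsection{Auxiliary estimates}

Given $T>0$, define
\[
\|F\|_{-1}^2=\sup_f\frac{\langle F,f\rangle^2}{D(f)+T^{-1}\|f\|^2}\le T\|F\|^2 .
\]
For $T'\le T$, the Kipnis-Varadhan inequality (see \cite[Lemma 2.4]{KLO}, and \cite{CLO} for time-dependent functions) reads
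\begin{equation}\label{eq:KV}
\E\Big[\sup_{t\le T'}\Big(\int_0^tF_s(\omega_s)ds\Big)^2\Big]\le C\int_0^{T'}\|F_s\|^2_{-1}ds .
\end{equation}
The version with the term $T^{-1}\|f\|^2$ follows from the usual one by writing $F_s=T^{-1}g_s-\mc Sg_s$ and using the Cauchy-Schwarz inequality for $T^{-1}g_s$. The Dynkin martingale of a smooth family $g_s$ has variance $2\int D(g_s)ds$, and $\|\mc Sg\|_{-1}^2\le D(g)$. Hence also
\begin{equation}\label{eq:corr}
\E\Big[\sup_{t\le T'}\Big(\int_0^t(\partial_s+\eps\mc A)g_s(\omega_s)ds-g_t(\omega_t)+g_0(\omega_0)\Big)^2\Big]\le C\int_0^{T'}D(g_s)ds .
\end{equation}

For a function $W$ of the columns in $I_L$, let $[W]_L^2=\sup_f\langle W,f\rangle^2/D_L(f)$. If $W$ has mean zero, let
\[
\mc N_L(W)=\inf\sum_i\sqrt{L_i}\,\min\big\{[W_i]_{L_i},\sqrt T\|W_i\|\big\}.
\]
The infimum is over finite decompositions $W=\sum_iW_i$, where $W_i$ is a mean zero function of the columns in $I_{L_i}$ and $1\le L_i\le L$. Note that $\mc N_L$ is a seminorm.

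\begin{lemma}\label{le:sum}
Suppose that, for every $x$, the function $G_x$ depends only on the columns to the right of $x+L$. Then
\[
\Big\|\sum_xG_x\,\tau_xW\Big\|_{-1}^2\le C\,\mc N_L(W)^2\sum_x\|G_x\|^2 .
\]
The same holds if every $G_x$ depends only on the columns to the left of $x-L$. In particular it holds for constants $G_x$.
\end{lemma}

\begin{proof}
It suffices to treat each $W_i$. Condition on the columns outside $x+I_{L_i}$, use the definition of $[W_i]_{L_i}$, and apply the Cauchy-Schwarz inequality. Each move belongs to at most $2L_i+1$ boxes, so we obtain the bound $CL_i[W_i]^2_{L_i}\sum_x\|G_x\|^2$. On the other hand, $G_x\tau_xW_i$ and $G_{x'}\tau_{x'}W_i$ are orthogonal for $x'>x+2L_i$, because $\tau_xW_i$ is independent of the other three factors. This gives the bound $CTL_i\|W_i\|^2\sum_x\|G_x\|^2$. The second case is symmetric.
\end{proof}

For a function $W$ of the columns in $I_M$ put
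\[
W^\circ=W-\psi_W(\rho)-\psi_W'(\rho)\bar\eta_0 .
\]
Since $\psi_W'(\rho)=\chi^{-1}\langle W,\sum_{I_M}\bar\xi_x\rangle$, we have $|\psi_W'(\rho)|\lesssim\|W\|_1$. The next lemma is the multiscale argument of \cite{GJ}, with attention to the dependence on $W$.

\begin{lemma}\label{le:road}
If $W$ depends only on the road in $I_M$, then for $L\ge M^3$
\[
\mc N_L(W^\circ)^2\lesssim\|W\|^2+(L+T/L)\|W\|_1^2 .
\]
\end{lemma}

\begin{proof}
For $L_i=2^iM^3\le L$, let $W_i$ be the average of $W^\circ$ over the permutations of the road in $I_{L_i}$. Let $c_A$ be the coefficients of $W^\circ$ in the orthonormal basis $\prod_{x\in A}(\bar\eta_x/\sqrt\chi)$. Then $c_\emptyset=0$, $\sum_{|A|=1}c_A=0$, and $|c_A|\le\chi^{-|A|/2}\|W\|_1$ for $|A|\ge2$. Therefore
\[
\|W_i\|^2=\sum_{d=2}^N\binom{2L_i+1}d^{-1}\Big(\sum_{|A|=d}c_A\Big)^2\le\|W\|_1^2\sum_{d\ge2}\Big(\frac{N^2}{\chi L_i}\Big)^d\lesssim\frac{\|W\|_1^2}{L_i^2}.
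\]
By the spectral gap, $[W^\circ-W_0]_{L_0}\lesssim\|W\|$ and $[W_i-W_{i+1}]_{L_{i+1}}\le CL_i\|W_i\|\lesssim\|W\|_1$. Write $W^\circ$ as a telescopic sum, and use the $L^2$ norm for the last $W_i$.
\end{proof}

\begin{proposition}[Replacement estimate]\label{pr:replace}
Let $\ell\ge0$ and $\lambda=\varphi^\ell$. Let $\mc E$ be an event determined by the substrate in a possibly empty interval $\Lambda_0\subset I_m$, with $P(\mc E)\lesssim\lambda^{-\theta}$. Let $W$ be a function of the columns in $I_m$ such that $|W|\le\one_{\mc E}$ and such that, whenever $W\ne0$, no run longer than $\ell$ meets $\Lambda_0$. Then for $L\ge M^3$ and $T\ge1$
\[
\mc N_L(W^\circ)^2\lesssim\lambda^{-\theta}\big(\lambda+T^{1-\theta}\big)+\lambda^{-2\theta}(L+T/L).
\]
\end{proposition}

\begin{proof}
Take $\Lambda=I_m$, and let $\Pi$ exchange all the substrate sites in $I_m$ with distinct road sites in $I_M\setminus I_m$. Then $W\circ\Pi$ depends only on the road, and $W^\circ=(W-W\circ\Pi)+(W\circ\Pi)^\circ$. Lemma \ref{le:road} bounds the second term.

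If $W\ne0$, a run of $\omega$ longer than $\ell$ is disjoint from $\Lambda_0$. Also, the substrate of $\Pi\omega$ is independent of $\mc E$. A union bound therefore gives
\[
P(W\ne0,\ R\ge r)\lesssim\lambda^{-\theta}\varphi^{-\theta r}\qquad\text{for }r>\ell .
\]
Let $r_*=\max\{\ell,\lceil\log_\varphi T\rceil\}$. Split $W$ into $X_\ell=W\one_{\{R\le\ell\}}$, the functions $X_r=W\one_{\{R=r\}}$ for $\ell<r\le r_*$, and $X_*=W\one_{\{R>r_*\}}$. Since $\langle X_r-X_r\circ\Pi,f\rangle=\langle X_r,f-f\circ\Pi\rangle$, Proposition \ref{pr:move} gives $[X_r-X_r\circ\Pi]_M^2\lesssim\varphi^r\|X_r\|^2$. This is $\lesssim\lambda^{1-\theta}$ for $r=\ell$, and $\lesssim\lambda^{-\theta}T^{1-\theta}$ for $\ell<r\le r_*$. Finally $T\|X_*-X_*\circ\Pi\|^2\lesssim\lambda^{-\theta}T^{1-\theta}$.
\end{proof}

Taking $\ell=0$ and $\Lambda_0=\emptyset$, we obtain, for every fixed local function $W$,
\begin{equation}\label{eq:local}
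\mc N_L(W^\circ)^2\lesssim T^{1-\theta}+L+T/L .
\end{equation}
This applies to $V$, for which $V^\circ=V$.

\subsection{Proof of Theorem \ref{th:first}}

A function $f\in L^2(\nu_\rho)$ which is invariant under the dynamics satisfies $D(f)=0$. Apply Proposition \ref{pr:move} to a fixed transposition, with $r=\lceil\log n\rceil$, and let $n\to\infty$. We find that $f$ is invariant under all transpositions, so it is constant by the Hewitt-Savage law.

The function in braces in the theorem is $W^\circ+\frac13\psi_W'(\rho)V$. Take $T=t_0n^\alpha$ and $L=\lceil\sqrt T\rceil$. By \eqref{eq:KV}, Lemma \ref{le:sum} and \eqref{eq:local}, the expectation is $\lesssim T^{-\theta}$. \qed

\section{Proof of the decorrelation estimate}\label{sec:dec}

\subsection{Long-lived patterns}

We say that $\ell$ consecutive columns form a \emph{zipper} if they read $\lb^k\la^{\ell-k}$ for some $0\le k<\ell$. This event has probability $\rho^{2\ell}\sum_{k<\ell}\varphi^{-k}\le C\rho^{2\ell}$.

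\begin{lemma}\label{le:zip}
Whatever the neighbouring columns are, the only allowed transition which destroys a zipper is $\lb^{\ell-1}\la\to\lb^\ell$.
\end{lemma}

\begin{proof}
A move of type 2 is forbidden in the first $\ell-1$ columns and has no effect in the last one. A move of type 1 in the $i$-th column is forbidden if $i<k$, because the right neighbour is $\lb$. It is forbidden if $i>k+1$, because the left neighbour is $\la$. The remaining moves change $k$ by one.
\end{proof}

Assume now that $z\le3/2$, so that $\rho^{2\ell}=\lambda^{-\theta}$ with $\lambda=\varphi^\ell$. Let $W_\ell$ be the indicator of the event that column $0$ is open, columns $1,\dots,\ell$ form a zipper, and $\sigma_{\ell+1}\ne\la$. Then
\[
\psi_{W_\ell}(r)=(1-r)(1-r^2)\,r^{2\ell}\sum_{k<\ell}\Big(\frac{1-r}r\Big)^k .
\]
The logarithmic derivative at $\rho$ is $2\ell/\rho+O(1)$, so $\psi_{W_\ell}'(\rho)\ge\lambda^{-\theta}$ for large $\ell$. Define
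\[
\Theta=\frac{W_\ell-\psi_{W_\ell}(\rho)}{\psi'_{W_\ell}(\rho)} .
\]
The next lemma says that $\Theta$ changes slowly, is not transported, and still follows the density.

\begin{lemma}\label{le:theta}
For large $\ell$ we have $\mc A\Theta=0$, $\|\Theta\|^2\le C\lambda^\theta$ and $D(\Theta)\le C\lambda^{\theta-1}$. For $L\ge M^3$ and $T\ge1$,
\[
\mc N_L(\Theta-\bar\eta_0)^2\lesssim\lambda^{1+\theta}+\lambda^\theta T^{1-\theta}+L+T/L .
\]
\end{lemma}

\begin{proof}
The first two claims are immediate. While the zipper is present, column $0$ stays open because column $1$ is not open, and $\sigma_{\ell+1}$ cannot become $\la$ because $\sigma_\ell=\la$. By reversibility, $D(W_\ell)$ is the equilibrium rate of exits from $\{W_\ell=1\}$. By Lemma \ref{le:zip} it is at most $C\chi^\ell=C\lambda^{-1-\theta}$. The last claim is Proposition \ref{pr:replace} with $\Lambda_0=[0,\ell+1]$, because $\Theta-\bar\eta_0=W_\ell^\circ/\psi'_{W_\ell}(\rho)$.
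\end{proof}

\subsection{Proof of Proposition \ref{pr:dec}}

Choose $\ell$ so that $\lambda=\varphi^\ell$ is comparable to $n^{1+\gamma}$, and hence to $n/|v|$. Let $T=t_0n^\alpha$ and $L=\lceil\sqrt T\rceil$. By assumption $T\ge n^c\lambda^{1+\theta}$ for some $c>0$. Since $\gamma\le1$, also $\eps^2T\ge n^c$.

Let $g(x)=n^{-1/2}G(x/n)$, and let $f_s$ be the evolution of $\sum_xg(x)\bar\xi_x$ under the adjoint semigroup. The energy identity gives
\[
\int_0^{2T}\big(D(f_s)+T^{-1}\|f_s\|^2\big)ds\le C .
\]
For a mean zero local function $W$ define
\[
u^W_s(x)=\langle f_s,\tau_xW\rangle=\E\big[\tau_xW(\omega_s)\,\mc Y^n_0(G)\big].
\]
By Lemma \ref{le:sum} and duality in $\ell^2(\Z)$,
\begin{equation}\label{eq:dual}
\frac1T\int_0^{2T}\|u^W_s\|^2_{\ell^2}\,ds\le\frac CT\,\mc N_L(W)^2 .
\end{equation}
Put $u=u^{\bar\xi_0}$ and $w=u^{3\Theta}$. By the Cauchy-Schwarz inequality, it is enough to prove that $T^{-1}\int_0^T\|u_s\|^2_{\ell^2}ds\to0$. We write $o(1)$ for a function of time and space, or of time and frequency, which tends to zero in the $L^2$ norm on the left of \eqref{eq:dual}.

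Since $3\Theta-\bar\xi_0=3(\Theta-\bar\eta_0)+V$, Lemma \ref{le:theta} and \eqref{eq:local} give $\mc N_L(3\Theta-\bar\xi_0)^2\lesssim\lambda^{1+\theta}+\lambda^\theta T^{1-\theta}$. Next, $\partial_sw=u^{3\mc S\Theta}$ and $[\lambda\mc S\Theta]_M^2\le\lambda^2D(\Theta)\le C\lambda^{1+\theta}$. Hence, by \eqref{eq:dual},
\begin{equation}\label{eq:stay}
u=w+o(1),\qquad\lambda\,\partial_sw=o(1).
\end{equation}
On the other hand, by \eqref{eq:current}, $\bar j_0=v\bar\xi_0+(\eta_0-\eta_1)+\eps U$, where $U$ is a fixed local function with $U=U^\circ$. So $\mc N_L(\bar j_0-v\bar\xi_0)^2\lesssim1+\eps^2T^{1-\theta}$, and \eqref{eq:dual} gives $u^{\bar j_0}=vu+\eps\,o(1)$. We insert this in the conservation law $\partial_su_s(x)=u_s^{\bar j_0}(x-1)-u_s^{\bar j_0}(x)$ and take Fourier transforms in $x$. Fix $\delta>0$. On the frequencies $\delta\le n|k|\le\delta^{-1}$ we get
\begin{equation}\label{eq:go}
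\lambda\,\partial_s\hat u=b(k)\hat u+o(1),\qquad b(k)=\lambda v(e^{-ik}-1),\qquad c\delta\le|b(k)|\le C/\delta .
\end{equation}

Average \eqref{eq:go} over $[s,s+\lambda]$, for $s\le T$. By \eqref{eq:stay}, the left hand side becomes
\[
\hat u_{s+\lambda}-\hat u_s=\hat w_{s+\lambda}-\hat w_s+o(1)=o(1),
\]
and the right hand side becomes $b(k)\hat w_s+o(1)=b(k)\hat u_s+o(1)$. Therefore $\hat u=o(1)$ on these frequencies, for $s\in[0,T]$.

The linear map $g\mapsto u_s$ commutes with translations and has norm at most $3\chi$ on $\ell^2(\Z)$. So $|\hat u_s|\le3\chi|\hat g|$. Since $|\hat g|^2\le Cn$ and $\int_{-\pi}^\pi k^2|\hat g|^2dk\le Cn^{-2}$, the remaining frequencies contribute $O(\delta)$. Letting $\delta\to0$ ends the proof. \qed

\section{Proof of the second-order Boltzmann-Gibbs principle}\label{sec:second}

The bounds \eqref{eq:KV} and \eqref{eq:local} alone do not reach the exponents of Theorem \ref{th:second}. We also use that the long-lived patterns are at rest while the density wave moves. This enters through the correctors in \eqref{eq:corr}, in the spirit of the resolvent bounds of \cite{LQSY}.

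\subsection{The linear term}

Choose $\ell$ so that $\lambda=\varphi^\ell$ is comparable to $n^{1+\gamma}$. Put $p=\lambda^{-\theta}$ and $T=\lambda/p$. We call a function $W$ of the columns in $I_M$ \emph{harmless} if
\[
\Big\|\sum_xh(x)\,\tau_x\bar W\Big\|^2_{-1}\lesssim p\lambda\,\|h\|_{\ell^2}^2\qquad\text{for all }h\in\ell^2(\Z).
\]

\begin{lemma}\label{le:harmless}
Each of the following conditions implies that $W$ is harmless:
\begin{enumerate}
\item[(a)] $\|W\|\lesssim p$;
\item[(b)] $[W]_M^2\lesssim p\lambda$;
\item[(c)] $W$ satisfies the assumptions of Proposition \ref{pr:replace} with the present $\ell$;
\item[(d)] $|W|\lesssim1$, $\|W\|_1\lesssim p$ and $E[W\mid\sigma]=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Cases (a) and (b) follow from Lemma \ref{le:sum}. In case (c), Proposition \ref{pr:replace} with $L=\lceil\sqrt T\rceil$ shows that $W^\circ$ is harmless, since $\sqrt T\le T^{1-\theta}\le\lambda$. The term $\psi'_W(\rho)\bar\eta_0$ falls under (a).

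In case (d), the function $E[W\mid\eta]$ is harmless by Lemma \ref{le:road} and (a). Subtracting it, we may assume that $E[W\mid\eta]=E[W\mid\sigma]=0$ and $\|W\|^2\lesssim p$. Let $W_{x,y}=W(\tau_x\sigma,\tau_y\eta)$. Then $W_{x,y}$ and $W_{x',y'}$ are orthogonal if $|x-x'|>2M$ or $|y-y'|>2M$. Moreover $W_{x,y+1}=W_{x,y}\circ\Pi_y$, where $\Pi_y$ is a cyclic permutation of the road in $[y-M,y+M+1]$. A telescopic sum gives
\[
\sum_xh(x)W_{x,x}=\frac1L\sum_x\sum_{d=1}^Lh(x)W_{x,x+d}+\sum_y(G_y-G_y\circ\Pi_y),
\]
where $G_y=\sum_{d=0}^{L-1}(1-d/L)h(y-d)W_{y-d,y}$. The first sum has squared $L^2$ norm $\lesssim p\|h\|_{\ell^2}^2/L$. For the second one, we use $\sum_y\|G_y\|^2\lesssim pL\|h\|_{\ell^2}^2$ and $\sum_y\|f-f\circ\Pi_y^{-1}\|^2\lesssim D(f)$. So the squared $\|\cdot\|_{-1}$ norm of the total is $\lesssim p(L+T/L)\|h\|_{\ell^2}^2$, and we take $L=\lceil\sqrt T\rceil$.
\end{proof}

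\begin{proposition}[Extraction of the slow part]\label{pr:slow}
There is a function $B$ of the substrate in $I_{3m}$ such that $V-B$ is harmless and
\[
|B|\le2,\qquad\|B\|^2\lesssim p,\qquad D(B)\lesssim p/\lambda .
\]
\end{proposition}

\begin{proof}
Since $V=(\eta_0-\zeta^1_0)+(\eta_0-\zeta^2_0)$, it suffices to treat $X=\eta_0-\zeta^i_0$ and to obtain $|B|\le1$. Let $\Pi$ be the transposition of these two sites, with $\Lambda=\{0\}$. Let $\mc P$ be the event that $I_m$ contains a zipper of length $\ell$, and let $\mc P'=\{\Pi\omega\in\mc P\}$. We have $P(\mc P)\lesssim p$. Write
\begin{equation}\label{eq:split}
X=X\one_{\mc P^c\cap\mc P'^c}+X\one_{\mc P^c\cap\mc P'}+\bar\eta_0\one_{\mc P}-\bar\zeta^i_0\one_{\mc P}.
\end{equation}

\emph{Step 1: the first three terms are harmless.} On $\mc P^c\cap\mc P'^c$ we have $R<\ell$ or $R=\infty$. The part of the first term on $\{R=\infty\}$ has negligible norm. Its part on $\{R=r\}$ is odd under $\Pi$, so by Proposition \ref{pr:move} it satisfies $[\,\cdot\,]_M^2\lesssim\varphi^r\varphi^{-\theta r}\le p\lambda$.

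The second term satisfies (c) of Lemma \ref{le:harmless}. Indeed, take $\Lambda_0=I_\ell$, and let $\mc E$ be the event that a change of the letter $\sigma_0$ can create a zipper containing $0$. Then $P(\mc E)\lesssim p$, and on $\mc P^c$ no run longer than $\ell$ meets $I_\ell$. The third term satisfies (d).

\emph{Step 2: construction of $B$.} Let $W=-\bar\zeta^i_0\one_{\mc P}$ and $J=I_{3m}$. Keep in $\mc D_J$ only the transitions between two words of $\mc P$. This defines a Dirichlet form $\mc D_{\mc P}\le\mc D_J$, whose generator $\mc Q$ is a Markov generator on $\mc P$, reversible for the restriction of $P$. Put $B=(1-\lambda\mc Q)^{-1}W$ on $\mc P$, and $B=0$ elsewhere. Then
\[
|B|\le\one_{\mc P},\qquad\lambda\,\mc D_{\mc P}(B)\le\langle W,B\rangle\lesssim p .
\]
Open boundary columns are the most permissive ones, so $D(B)\le\mc D_J(B)\le\mc D_{\mc P}(B)+\mc D_J(\one_{\mc P})$. By Lemma \ref{le:zip}, a transition out of $\mc P$ ends in a word containing $\lb^\ell$. Hence $\mc D_J(\one_{\mc P})\lesssim\chi^\ell\le p/\lambda$, and $B$ satisfies the stated bounds. The function $F=W-B=-\lambda\mc QB$ satisfies
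\begin{equation}\label{eq:F}
|F|\le2\,\one_{\mc P},\qquad\langle F,g\rangle^2\le\lambda^2\mc D_{\mc P}(B)\,\mc D_J(g)\lesssim p\lambda\,\mc D_J(g)
\end{equation}
for every function $g$ of $\sigma_J$.

\emph{Step 3: $F$ is harmless.} Let $y_\pm=\pm(3m+1)$ be the columns adjacent to $J$. With $K$ as in Lemma \ref{le:reservoir} and $k=\lfloor\rho N\rfloor$, put
\[
O_\pm=\frac{1-\zeta^2_{y_\pm}}{1-\rho},\qquad Z=\frac{\one_{\{K=k\}}}{P(K=k\mid\sigma)} .
\]
The denominator of $Z$ is at least $c/\sqrt N$. Decompose
\[
F=F(1-O_+)+FO_+(1-O_-)+FO_+O_-(1-Z)+FO_+O_-Z .
\]
The third term satisfies (d), since $E[Z\mid\sigma]=1$. For the fourth, condition on the coordinates not counted in $K$. The conditional expectation of $FZf$ is $\langle F,g\rangle$, with $g=E_k[f\mid\sigma_J]$, and the factor $O_+O_-$ ensures that $y_\pm$ are open. So \eqref{eq:F} and Lemma~\ref{le:reservoir} give
\[
\langle FO_+O_-Z,f\rangle^2\lesssim p\lambda\,E[\Gamma_M(f)\mid K=k]\lesssim p\lambda\,D_M(f),
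\]
which is (b).

The first term is a constant multiple of $F\bar\eta_{y_+}+F(\zeta^2_{y_+}-\eta_{y_+})$, and $F\bar\eta_{y_+}$ satisfies (d). The other summand is odd under the transposition of $\zeta^2_{y_+}$ and $\eta_{y_+}$. Let $R$ now refer to this transposition, with $\Lambda=\{y_+\}$. The part on $\{R\le\ell\}$ satisfies (b), by Proposition \ref{pr:move} and $\|F\|^2\lesssim p$. Since $R$ is independent of $\mc P$, the part on $\{R>\ell\}$ has squared norm $\lesssim p^2$ and satisfies (a). The second term is treated in the same way at $y_-$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:second} (i)]
Let $T'=t_0n^\alpha$. By assumption $T'\le n^{-c}\lambda/p$ for some $c>0$. Since $\|\partial_sh_s\|_{\ell^2}\le C/\lambda$, inequality \eqref{eq:KV} shows that the contribution of $V-\bar B$ to $\E[\sup_t\mc R^n_t(H)^2]$ is $\lesssim T'p/\lambda$, which vanishes.

The contribution of $\bar B$ to $\mc R^n$ is $-\int\partial_sg_s(\omega_s)\,ds$, where $g_s=\sum_xh_s(x)\tau_x\bar B$. We have $\mc Ag_s=0$. Each move changes $O(m)$ translates of $B$, so $D(g_s)\lesssim p/\lambda$. By \eqref{eq:corr}, it remains to show that $\sup_{s\le T'}|g_s(\omega_s)|\to0$ in $L^2$.

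The summands of $g_s$ are independent at distance larger than $6m$. By Rosenthal's inequality there is $c'\in(0,1/4)$ such that $E[g_s^k]\le C_kn^{-c'k}$ for every even $k\ge4$. A single move changes $g_s$ by at most $n^{-c'}$. Both $|\partial_sg_s|$ and the sum of the absolute increments of $g_s$ over all moves are at most $n$. So the expected total variation of $g_s(\omega_s)^k$ on $[0,T']$ is at most $C_kT'n^{1-c'(k-1)}$. This vanishes for $k$ large.
\end{proof}

\subsection{The quadratic term}

Let $q(x)$ be coefficients which may depend on the substrate, and put $|q|^2=\sum_x\|q(x)\|^2$. For a probability $\iota$ on $\{1,\dots,L\}$ define
\[
Q[q,\iota]=\sum_x\sum_dq(x)\iota(d)\,\bar\eta_x\bar\eta_{x+d},\qquad Q[q]=\sum_xq(x)\,\bar\eta_x\bar\eta_{x+1}.
\]
The following lemma is a form of the second-order principle of \cite{GJ,GJS} for the road alone.

\begin{lemma}\label{le:quad}
For every $T>0$,
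\[
\|Q[q]-Q[q,\iota]\|^2_{-1}\le CL|q|^2,\qquad\|Q[q,\iota]\|^2\le\|\iota\|_{\ell^2}^2|q|^2,\qquad\|Q[q]\|^2_{-1}\le C\sqrt T\,|q|^2 .
\]
\end{lemma}

\begin{proof}
We have $Q[q]-Q[q,\iota]=\sum_y(\eta_y-\eta_{y+1})G_y$, where $G_y=\sum_{d=1}^{L-1}\iota((d,L])\,q(y-d)\bar\eta_{y-d}$. The function $G_y$ does not depend on $\eta_y,\eta_{y+1}$. So the scalar product of the $y$-th term with $f$ is $-\frac12\langle(\eta_y-\eta_{y+1})G_y,\nabla^0_yf\rangle$. Since $\sum_y\|G_y\|^2\le L|q|^2$, the first bound follows. The second one holds by orthogonality. For the third, take $\iota$ uniform and $L=\lceil\sqrt T\rceil$ if $T\ge1$, and use the $L^2$ norm if $T<1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:second} (ii)]
Here $z=1+\theta$ and $v\ne0$ is fixed. Take $T=n^{1+\theta}$ and $T'=tn^\alpha$, and write $\mc V(F)=\E[(\int_0^{T'}F_s(\omega_s)ds)^2]$. We have $|q_s|^2\le Cn^{-2}$ and $|\partial_sq_s|^2\le Cn^{-4}$. Let $\pi_L$ be the uniform probability on $(2L,3L]\cap\Z$, let $\iota_L(d)=\frac12(\pi_L(d)+\pi_L(d-1))$, and let $Q^L_s=Q[q_s,\iota_L]$. By Lemma \ref{le:quad},
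\[
\mc V(Q[q]-Q^L)\le\frac{CT'L}{n^2},\qquad\mc V(Q^L)\le\frac{CT'^2}{Ln^2}.
\]
The first bound vanishes for $L=\lceil n^{1-\theta}\rceil$, and the second one for $L\ge n$. There are $O(\log n)$ dyadic scales in between. It is therefore enough to prove that
\begin{equation}\label{eq:dyadic}
\mc V(Q^L-Q^{2L})\lesssim T'n^{-1-\theta}+n^{\theta-1}\qquad\text{for }n^{1-\theta}\le L\le n .
\end{equation}

Take $\Theta$ from Lemma \ref{le:theta}, with $\lambda$ comparable to $L$. Let $\pi=\pi_L-\pi_{2L}$ and
\[
\Xi=\sum_d\Big(\sum_{i<d}\pi(i)\Big)\bar\xi_d,\qquad\Delta=\sum_d(\iota_L-\iota_{2L})(d)\,\bar\eta_d .
\]
Both functions depend on the columns in $(2L,6L+1]$, and $\|\Xi\|^2\le CL$, $\|\Delta\|^2\le C/L$. By \eqref{eq:current},
\[
\eps\mc A\,\Xi=3v\Delta-2\eps\sum_d\pi(d)\bar\eta_d\bar\eta_{d+1}.
\]
Define
\[
g_s=\sum_xq_s(x)\,\tau_x(\Theta\,\Xi),\qquad\tilde q_s(y)=\sum_xq_s(x)\pi(y-x)\,\tau_x\Theta .
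\]
Translates of $\Theta$ at distance larger than $\ell+1$ are independent. Hence $|\tilde q_s|^2\lesssim n^{-2}L^{\theta-1}$ and, by the orthogonality used in Lemma \ref{le:sum}, $\|g_s\|^2\lesssim n^{-2}L^{1+\theta}\le n^{\theta-1}$.

A move of type 1 or 2 leaves $\xi$ unchanged and changes at most $\ell+2$ translates of $\Theta$. These moves contribute $\lesssim|q_s|^2D(\Theta)\|\Xi\|^2\le Cn^{-2}L^\theta$ to $D(g_s)$. For the road, $\nabla^0_yg_s=(\eta_y-\eta_{y+1})\tilde q_s(y)$. Thus $D(g_s)\lesssim n^{\theta-2}\le n^{-1-\theta}$. By \eqref{eq:corr}, $\mc V((\partial_s+\eps\mc A)g)$ satisfies the bound in \eqref{eq:dyadic}.

Since $\Theta$ depends only on the substrate,
\[
(\partial_s+\eps\mc A)g_s=3v(Q^L_s-Q^{2L}_s)+F^1_s+F^2_s-2\eps Q[\tilde q_s],
\]
where
\[
F^1_s=\sum_x\big(3vq_s(x)\tau_x\Delta+\partial_sq_s(x)\tau_x\Xi\big)\,\tau_x(\Theta-\bar\eta_0),\qquad F^2_s=\sum_x\partial_sq_s(x)\,\bar\eta_x\,\tau_x\Xi .
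\]
The squared norms of the coefficients in $F^1_s$ have sum at most $Cn^{-2}L^{-1}$. Lemmas \ref{le:sum} and \ref{le:theta} give
\[
n^2\|F^1_s\|^2_{-1}\lesssim L^\theta+(T/L)^{1-\theta}+T/L^2\le n^\theta+n^{2\theta(1-\theta)}+n^{3\theta-1}.
\]
Next, $n^2\|F^2_s\|_{-1}^2\le n^2T\|F^2_s\|^2\le CTLn^{-2}\le Cn^\theta$. By Lemma \ref{le:quad},
\[
n^2\|Q[\tilde q_s]\|^2_{-1}\lesssim\sqrt T\,L^{\theta-1}\le(T/L)^{1-\theta}.
\]
Since $\theta\le1/2$, each of these three bounds is $\lesssim n^{1-\theta}$. Now \eqref{eq:KV} gives \eqref{eq:dyadic}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:second} (iii)]
The first bound follows from \eqref{eq:KV} and Lemma \ref{le:quad}, with $T=|t-s|n^2$.

Let now $\gamma=1/2$, $T=t_0n^2$ and $L=\lfloor\delta n\rfloor$. We change the integrand $Q[q_s]$ of $\mc B^n$ in three steps. We use that a function of squared norm $\kappa n^{-3}$ contributes at most $C\eps^2T^2\kappa n^{-3}\le C\kappa$ to the second moment.

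First, replace $Q[q_s]$ by $Q[q_s,\iota]$, where $\iota(d)=2(L-d)/(L(L-1))$. By Lemma \ref{le:quad} the error is at most $C\eps^2TLn^{-2}\le C\delta$.

Second, let $\bar\eta^L_x=L^{-1}\sum_{i=1}^L\bar\eta_{x+i}$. Since $\sum_xq_s(x)=0$,
\[
\sum_xq_s(x)(\bar\eta^L_x)^2=\frac1{L^2}\sum_x\sum_{i=1}^Lq_s(x-i)(\bar\eta_x^2-\chi)+\frac2{L^2}\sum_x\sum_{d=1}^{L-1}\sum_{i=1}^{L-d}q_s(x-i)\,\bar\eta_x\bar\eta_{x+d}.
\]
For $i\le L$ we have $|q_s(\cdot-i)-q_s|\le C\delta/n$. So this function differs from $Q[q_s,\iota]$ by a function of squared norm at most $Cn^{-2}(L^{-2}+\delta^2L^{-1})\le Cn^{-3}(\delta+o(1))$.

Third,
\[
\sum_xq_s(x)\big\{9(\bar\eta^L_x)^2-(\bar\xi^L_x)^2\big\}=\sum_x\sum_{|d|<L}k_s(x,d)\,(3\bar\eta_{x+d}+\bar\xi_{x+d})\,\tau_xV,
\]
where $k_s(x,d)$ is $L^{-2}$ times the sum of $q_s(y)$ over the $y$ such that $x,x+d\in(y,y+L]$. Thus $\sum_xk_s(x,d)^2\le Cn^{-2}L^{-2}$ and $\sum_xk_s(x,0)=0$. The terms with $|d|\le\lceil\sqrt n\rceil$ have total squared norm $O(n^{-3/2}L^{-2})=o(n^{-3})$. To the other terms we apply Lemma \ref{le:sum} and \eqref{eq:local} with boxes of size $\lceil\sqrt n\rceil$, separately for $d>0$ and $d<0$. By \eqref{eq:KV} they contribute
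\[
\lesssim\eps^2T\,\big(T^{1-\theta}+Tn^{-1/2}\big)\,n^{-2}L^{-1},
\]
which vanishes for fixed $\delta$. This ends the proof.
\end{proof}

\end{document}
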